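# Graphs of Maximum Degree Four Have Polylogarithmic Slope Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** The slope number of a graph is the least number of edge slopes in a straight-line drawing. It is known to be bounded for maximum degree 3 and to grow polynomially for maximum degree 5. For the remaining case, we prove that every $n$-vertex graph of maximum degree 4 has slope number $\log^{O(1)} n$, and that almost all 4-regular graphs have slope number at most 8.

## 1 Introduction

A *straight-line drawing* of a graph $G$ maps the vertices to distinct points of the plane such that the segment joining the ends of an edge contains no further vertex. Edges may cross. The *slope number* $\mathsf{sn}(G)$, introduced by Wade and Chu [19], is the least number of distinct edge slopes in such a drawing.

Drawings with two slopes are, up to an affine map, rectilinear drawings. Casel, Fernau, Grigoriev, Schmid and Whitesides [7] observed that the graphs with such drawings are exactly the unit square grid visibility graphs, in which vertices are unit squares and edges are axis-parallel lines of sight. These graphs have maximum degree 4, but they include neither $K_3$ nor $K_{2,3}$. This raises the question of how many directions are needed to represent *all* graphs of maximum degree 4.

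Dujmović, Suderman and Wood (see [9]) asked whether the slope number is bounded by a function of the maximum degree. Barát, Matoušek and Wood [3] and Pach and Pálvölgyi [17] showed that it is not: some $n$-vertex graphs of maximum degree 5 need $n^{1/6-o(1)}$ slopes [17]. For maximum degree 3, five slopes suffice [13], and even four [16]. Degree 4 has remained open since 2006, and Mukkamala and Pálvölgyi [16] single it out as the main question (see also [15]). There are good bounds for special classes, namely a constant for planar graphs of bounded degree [12] and $O(\log n)$ for bounded degree and bounded treewidth [9]. We know of no earlier subpolynomial bound for all graphs of maximum degree 4.

Degree 4 is critical for the following reason. Prescribing the slope of an edge imposes one linear equation on the $2n$ coordinates. Translations and scaling preserve slopes, so the equations of a drawing have rank at most $2n-3$. A 4-regular graph has $2n$ edges, which leaves no freedom for keeping vertices apart and even requires three exact dependencies. Giving a few edges private slopes does not help in general, since a graph can have many components or other dense parts, and all of them must share the same slopes.

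We prove that $\log^{O(1)} n$ slopes suffice for every graph of maximum degree 4 (Theorem 3). Hence 5 is the smallest degree for which the slope number grows polynomially. We also prove that 8 slopes suffice for almost all 4-regular graphs (Theorem 2). We do not decide whether a constant suffices for all of them. The main text gives the statements and the ideas, and the Appendix gives complete proofs.

## 2 Preliminaries

Graphs are finite and simple, and logarithms are binary. A *placement* assigns to each vertex $v$ a point $p_v=(x_v,y_v)$; it need not be injective.

A *strip* is a sequence of distinct vertices $v_1,\dots,v_k$ in which $v_i$ and $v_j$ are adjacent whenever $1\le|i-j|\le2$. If the maximum degree is 4, then $v_3,\dots,v_{k-2}$ have no further neighbours. A subdivision of $K_4$ in a graph is *good* if its six paths are induced paths and at least one of them is a single edge.

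Let $G=(V,E)$ and $R\subseteq E$. A *path system* $\mathcal L$ of $G-R$ is a partition of $E\setminus R$ into paths. Paths with at least two edges are *long*, and we require that

- every long path is an induced path of $G$;
- an inner vertex of a long path lies on no other long path;
- two long paths share at most one vertex.

The *path of* an edge $e$ is the member of $\mathcal L$ containing $e$, or $e$ itself if $e\in R$. Each path will be drawn on a line. For $W\subseteq V$, let
$$f(W)=2|W|-\sum_{\ell\in\mathcal L}\max\{|W\cap\ell|-1,\,0\}.$$
This counts the degrees of freedom of $W$ when all slopes are prescribed. Each summand is a convex function of $|W\cap\ell|$, so $f$ is submodular. We call $\mathcal L$ *sparse* if $f(W)\ge3$ whenever $|W|\ge2$.

For a placement $p$, the matrix $M(p)$ has one row for each edge $uv\in E\setminus R$, namely the linear form $q\mapsto\det(p_u-p_v,\,q_u-q_v)$ on placements $q$.

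Besides the Perron–Frobenius theorem and the Lovász Local Lemma [2], we use two known facts.

**Fact A** ([11, Lemmas 3.1 and 3.2]). Fix $d>d'\ge2$. Every $N$-vertex graph of average degree at least $d$ has a cycle of length $O(\log N)$, and a subgraph of average degree at least $d'$ and diameter $O(\log N)$.

**Fact B** ([1, Lemma 2.1]). A non-zero polynomial of degree less than $m$ in each variable does not vanish identically on a product of sets of size $m$.

## 3 Unions of Two Hamilton Cycles

Two paths on the same vertex set can be drawn by ordering the $x$-coordinates along one and the $y$-coordinates along the other [6]. This idea also underlies the two-layer drawings of degree-4 graphs in [10]. If the gaps between consecutive coordinates are taken from a suitable Perron vector, only four slopes occur.

**Theorem 1.** *Let $G$ be the union of two edge-disjoint Hamilton cycles, and suppose that every cut with at least two vertices on each side has more than four edges. Then $\mathsf{sn}(G)\le8$.*

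Random 4-regular graphs satisfy both hypotheses, which gives the following.

**Theorem 2.** *A uniformly random labelled 4-regular graph on $n$ vertices has slope number at most 8 with probability tending to 1.*

The slopes in Theorem 1 depend on the graph. The theorem therefore gives no bound even for disjoint unions of such graphs, and the general case needs a different method.

## 4 Graphs of Maximum Degree Four

The plan has three steps. First we confine all dependencies among the slope equations to small *blocks* of vertices. Then we find a placement with few slopes that is non-degenerate inside each block, although it maps many vertices to the same point. Finally we perturb the slopes of the edges between blocks so that all vertices move apart. These edges take part in no dependency, so the perturbed equations remain solvable.

### 4.1 Combinatorial Properties

A subdivision of $K_4$ whose six paths are drawn straight carries a dependency: five of its slopes determine the sixth. We will move the dependencies into small subdivisions of this kind. The square of a cycle contains no small one, so we first shorten long strips. They are restored later by folding them into tiny self-similar clusters.

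**Lemma 1.** *For every graph $G$ of maximum degree at most 4, there is a graph $G'$ of maximum degree at most 4, with no more vertices than $G$ and no strip of 10 vertices, such that $\mathsf{sn}(G)=O(\mathsf{sn}(G')^7)$.*

Long strips are the only obstruction. The next lemma adapts the argument of Fiorini, Joret, Theis and Wood [11] for small $K_4$-minors at average degree above 4.

**Lemma 2.** *There is a constant $\gamma>0$ with the following property. Every graph of maximum degree at most 4 with $N\ge2$ vertices, at least $(2-\gamma)N$ edges and no strip of 10 vertices contains a good subdivision of $K_4$ with $O(\log^2N)$ vertices.*

The following is the main combinatorial step.

**Lemma 3.** *Let $G=(V,E)$ have $n$ vertices, maximum degree at most 4 and no strip of 10 vertices. There are a set $R\subseteq E$, a sparse path system $\mathcal L$ of $G-R$ and a partition of $V$ into blocks of size at most $b=O(\log^2n)$ such that*

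1. *every long path lies in a block;*
2. *the ends of every $r\in R$ belong to a set $W_r$ that lies in a block and has $f(W_r)=3$.*

The set $W_r$ will be rigid up to translation and scaling, so the edge $r$ gets the right slope automatically.

To prove the lemma, we insert the surplus edges one at a time. Each creates a unique minimal set with $f=2$, called the *core*. A large core contains a small good subdivision, and straightening a suitable part of it shrinks the core. This resembles the splitting-off of vertices in rigidity circuits [4]. The difficulty is that straightening must not create a second dependency, and that straight paths must not accumulate.

### 4.2 The Drawing

The next lemma is a case of Whiteley's theorem on parallel redrawings [20] (see [18] for graphs). We include a short proof for completeness.

**Lemma 4.** *If $\mathcal L$ is sparse, there is an injective placement $p$ in which every path is collinear and the rows of $M(p)$ are independent.*

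We now give up injectivity in order to move to a small grid.

**Lemma 5.** *In the situation of Lemma 3, there is a placement $p$ with the following properties.*

- **(B1)** *The rows of $M(p)$ are independent.*
- **(B2)** *Every path lies on a line. Along every path, and along every edge of $R$, the $x$-coordinates are strictly monotone.*
- **(B3)** *If a vertex $w$ is in the same block as an end of an edge $e$, and $w$ is not on the path of $e$, then $p_w$ is not on the line through $e$.*
- **(B4)** *The edges have $b^{O(1)}$ distinct slopes.*

We colour the edges between blocks and change all slopes of one colour by the same small amount. To first order, the distance between a vertex and an edge changes by a linear form whose support is connected. The colouring has to prevent cancellation in all these forms at once. For small supports we use a centred colouring, as studied for bounded degree in [8].

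**Lemma 6.** *Let $J$ be a graph of maximum degree at most $\Delta$, where $\Delta\ge1$. Let $N\ge2$ non-zero vectors in $\mathbb R^{V(J)}$ be given, each with a support that is connected in $J$. Then $V(J)$ can be coloured with $O(\Delta^2\log^2N)$ colours such that each vector has a non-zero sum over some colour class.*

**Lemma 7.** *In the situation of Lemma 3, $\mathsf{sn}(G)\le(b\log n)^{O(1)}$.*

Lemmas 1, 3 and 7 together give our main result.

**Theorem 3.** *There is a constant $c$ such that every $n$-vertex graph of maximum degree at most 4 has slope number $O(\log^cn)$.*

After scaling such a drawing, we can replace the vertices by unit squares without obstructing any edge. In the terminology of [7], every graph of maximum degree 4 thus becomes a weak unit square visibility graph once $\log^{O(1)}n$ directions of sight are allowed.

## 5 Conclusions

It remains open whether the slope number is bounded for maximum degree 4. By Theorem 3, any lower bound is at most polylogarithmic, and by Theorem 2, it cannot come from a uniformly random 4-regular graph. Our exponent $c$ is large, and we have not tried to optimise it.

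Logarithms enter the proof in two places: the size of the subdivisions in Lemma 2, and the number of colours in Lemma 6. Since 4-regular graphs can have logarithmic girth, the subdivisions cannot have bounded size. A constant bound along these lines would therefore need a way to keep long paths straight without spending slopes. It would also be interesting to know whether few slopes can be combined with polynomial area.

## Appendix

### Proof of Theorem 1

Delete a vertex $z$. The two cycles become Hamilton paths $P_1,P_2$ of $G-z$. For an edge $e$ of one path, let $I(e)$ be the edge set of the subpath of the other path between the ends of $e$. Define a matrix $A$ by $A_{ee'}=1$ if $e'\in I(e)$, and $A_{ee'}=0$ otherwise.

The matrix $A$ is irreducible. To see this, let $F$ be a non-empty edge set with $I(e)\subseteq F$ for all $e\in F$, and let $W$ be the vertex set of a component of $F$. Both $P_1\cap F$ and $P_2\cap F$ connect $W$. So $W$ spans $2|W|-2$ edges of $F$, and at most four edges of $G$ leave $W$. By hypothesis $W=V(G)\setminus\{z\}$, and hence $F$ contains all edges of $G-z$.

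By the Perron–Frobenius theorem, $A\lambda=\rho\lambda$ for some positive vector $\lambda$ and some $\rho>0$. Let $y$ increase by $\lambda_e$ along each edge $e$ of $P_1$, and let $x$ increase by $\lambda_e$ along each edge $e$ of $P_2$. An edge $e$ of $P_1$ has height $\lambda_e$ and width $\sum_{e'\in I(e)}\lambda_{e'}=\rho\lambda_e$, so its slope is $\pm1/\rho$. Likewise, the edges of $P_2$ have slope $\pm\rho$.

The ends of each edge are consecutive in one coordinate, so no edge contains a further vertex. Placing $z$ off all lines through two vertices adds at most four slopes. ∎

### Proof of Theorem 2

With probability tending to 1, a random 4-regular graph has the following three properties.

- It decomposes into two Hamilton cycles [14].
- At least $\alpha|W|$ edges leave every set $W$ with $|W|\le n/2$, for an absolute constant $\alpha>0$ [5].
- No subgraph with at most $4/\alpha$ vertices has more edges than vertices [21].

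Suppose that at most four edges leave a set $W$ with $2\le|W|\le n/2$. Then $|W|\le4/\alpha$, and $W$ spans at least $2|W|-2$ edges. This is impossible for $|W|=2$ and contradicts the third property for $|W|\ge3$. So Theorem 1 applies. ∎

### Proof of Lemma 1

As long as there is a strip with at least 10 vertices, take a longest one, $v_1,\dots,v_k$. Delete its *tail* $v_5,\dots,v_{k-4}$. Add a vertex $c$ and five edges so that
$$S=(v_1,v_2,v_3,v_4,c,v_{k-3},v_{k-2},v_{k-1},v_k)$$
is a strip. The maximum degree stays at most 4, and the number of vertices drops. Let $G'$ be the final graph.

**The steps do not interfere.** We claim that no later step uses a strip that meets $T=\{v_3,v_4,c,v_{k-3},v_{k-2}\}$. As long as this holds, the vertices of $S$ keep their neighbourhoods. Indeed, a step only affects vertices whose neighbours all lie in its strip, and every vertex of $S$ has a neighbour in $T$.

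Suppose that a strip with at least 10 vertices meets $T$. It has a triangle inside $S$ and a vertex outside $S$. Hence it has consecutive triangles $wyz$ and $xyz$ with $w,y,z\in S$ and $x\notin S$. Then $y,z\in\{v_1,v_2,v_{k-1},v_k\}$. Since the original strip was longest, $yz$ is neither $v_1v_2$ nor $v_{k-1}v_k$. So, say, $y\in\{v_1,v_2\}$ and $z\in\{v_{k-1},v_k\}$.

No vertex of $T$ is adjacent to both $y$ and $z$, so by symmetry we may assume $w\in\{v_1,v_2\}$. Now $z$ is adjacent to $v_1$, $v_2$, $x$ and two further vertices of $S$. This contradiction proves the claim. In particular, the sets $T$ of different steps are disjoint.

**Restoring the tails.** Take a drawing of $G'$ with $K$ slopes. The vertex $c$ and its four neighbours form three non-degenerate triangles with seven edges in total. So the neighbours lie at $c+\lambda_c\zeta_1,\dots,c+\lambda_c\zeta_4$, where $\lambda_c\neq0$ and $(\zeta_1,\dots,\zeta_4)$ comes from a list of at most $K^7$ quadruples.

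Choose vectors $w_1,\dots,w_6$ such that these vectors and their 15 differences are non-zero, pairwise non-parallel and not parallel to any $\zeta_i$ in the list. Give a tail vertex $v_i$ the *depth* $j=i-4$ if $i\le k/2$, and $j=k-3-i$ otherwise. Its *type* $t\in\{1,\dots,6\}$ records $j\bmod3$ and whether $i\le k/2$. For a small $\rho>0$, place $v_i$ at
$$c+\lambda_c\rho^jw_t.$$
Then remove $c$ and the added edges.

Adjacent tail vertices have different types, and their depths differ by at most 2. So the edges inside tails have $O(1)$ slopes. An edge leaving a tail has direction $\zeta_i-\rho^jw_t$ with $j\le2$, which gives $O(K^7)$ slopes.

It remains to check that this is a drawing. Consider an edge with an end in a tail, and a third vertex in the same tail. Their collinearity determinant is a polynomial in $\rho$, and it is non-zero in each of the following cases.

- The edge lies in the tail and only two types occur. Then two of the points lie on one ray from $c$, and the remaining point is off the line of that ray.
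- The edge lies in the tail and three types occur. Then the determinant is a sum of three non-zero monomials. They can only cancel if the three depths agree, and this would make three of the $w_t$ collinear.
- The edge leaves the tail. Then the lowest coefficient is a non-zero multiple of some $\det(\zeta_i,w_t)$ or $\det(\zeta_i,w_t-w_{t'})$.

So these incidences do not occur for small $\rho$. All other incidences are excluded by continuity, since each tail converges to its vertex $c$ as $\rho\to0$. ∎

### Proof of Lemma 2

Let $F$ be the graph. It suffices to find a small subdivision of $K_4$ in which one path is a single edge. A smallest such subdivision is good, since chords give shortcuts.

**Growing 2-trees.** Start with the vertex set $B$ of an edge, and suppose that some $z\notin B$ has at least two neighbours in $B$. We maintain that $F[B]$ is a 2-tree.

- If $z$ has three pairwise adjacent neighbours in $B$, we have found a $K_4$.
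- Suppose that $z$ has non-adjacent neighbours $x,y\in B$. A minimal $x$–$y$ separator in a 2-tree is an edge $uv$. The components $X\ni x$ and $Y\ni y$ of $F[B]-\{u,v\}$ are both adjacent to $u$ and to $v$. The branch sets $\{u\},\{v\},X\cup\{z\},Y$ then give a subdivision of $K_4$ in which $uv$ is one of the paths.
- Otherwise we add $z$ to $B$ and repeat.

By induction, a 2-tree of maximum degree at most 4 is a strip, apart from two graphs on 5 and 6 vertices that cannot be extended. These are three triangles on a common edge, and a triangle with a further triangle on each side. So $|B|\le9$ throughout, and the first two cases finish the proof. We may therefore assume that the process always ends with a set $B$ in which no outside vertex has two neighbours.

**Raising the density.** Since $F$ has at least $N$ edges, we can start from $\beta N$ edges at pairwise distance at least 20, for a constant $\beta>0$. Contract each resulting set $B$. This creates no parallel edges, and the contracted vertices have pairwise distance at least 3. Each contraction removes $2|B|-3$ edges and $|B|-1$ vertices, so it raises $|E|-2|V|$ by one. For $\gamma=\beta/2$, the contracted graph $F'$ has average degree at least $4+\beta$.

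By Fact A, $F'$ has a subgraph of average degree at least $4+\beta/2$ with a breadth-first search tree $T$ of depth $O(\log N)$. By Fact A again, the non-tree edges of this subgraph contain a cycle $\Gamma$ of length $O(\log N)$. Let $T'$ be the smallest subtree of $T$ containing $V(\Gamma)$, and let $z$ be its vertex nearest to the root. The graph $\Gamma\cup T'$ has $O(\log^2N)$ vertices. It is 2-connected because all leaves of $T'$ lie on $\Gamma$.

**A 3-connected part.** In $\Gamma\cup T'$, suppress all vertices of degree 2 other than $z$, and call the result $Q$. No vertex of $\Gamma$ is suppressed. Depth is monotone along each suppressed path, while the ends of an edge of $\Gamma$ differ in depth by at most 1. Hence $Q$ is simple, and all its vertices except possibly $z$ have degree at least 3.

Fix a neighbour $z'$ of $z$. Let $A$ be a minimal non-empty subset of $V(Q)\setminus\{z,z'\}$ with at most two neighbours outside $A$. Then $A$ is connected, $|A|\ge2$, and $A$ has exactly two outside neighbours $x,y$. Let $D=Q[A\cup\{x,y\}]+xy$.

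The graph $D$ is 3-connected, since a separator of size at most 2 would cut off a proper subset of $A$. If $xy$ is not an edge of $Q$, then $Q$ has a vertex outside $D$. By 2-connectivity, $xy$ can then be replaced by a path outside $A$.

The graph $D-xy$ contains a cycle, and this cycle uses an edge of $\Gamma$. So some $u\in A$ lies on $\Gamma$. Let $v,v'$ be its neighbours on $\Gamma$. Take a cycle through $v$ and $v'$ in $D-u$, and a path in $D-\{v,v'\}$ from $u$ to this cycle. Together with $uv$ and $uv'$, they give a subdivision of $K_4$ in $\Gamma\cup T'$ in which $uv$ and $uv'$ are two of the six paths.

**Undoing the contractions.** Expand each contracted vertex of the subdivision to a path or tripod inside its set $B$. At most one of $u,v,v'$ is contracted. If $u$ is not, then one of $uv,uv'$ remains an edge between branch vertices.

Otherwise, let the three edges at $u$ leave $B$ at $a,a',a''$, where $a$ belongs to $uv$ and $a'$ to $uv'$. If two of these vertices coincide, we take that vertex as the branch vertex. If they are distinct, then $F[B]$ is 2-connected, and two internally disjoint paths from $a$ to $a'$ and $a''$ make $a$ the branch vertex. In both cases the branch vertex is $a$ or $a'$, so one path is a single edge. ∎

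### Proof of Lemma 3

Let $h=O(\log^2n)$ bound the size of the subdivisions given by Lemma 2. We maintain a spanning subgraph of $G$ with a path system, and we use two observations.

**(a)** Merging two paths at a common end $y$ lowers $f(X)$ by one if $y\notin X$ and $X$ meets both paths. Otherwise it does not change $f(X)$.

**(b)** A *loose end* of $X$ is a pair $(\ell,a)$ where the path $\ell$ meets $X$ and $a\notin X$ is an end of $\ell$. The set $X$ has at most $2f(X)$ loose ends. Indeed, a path with $k\ge1$ vertices in $X$ and $j$ ends outside $X$ contributes $2(k-1)+j$ to the degree sum of $X$, which is at most $4|X|$.

**Clusters.** Start with a maximal spanning subgraph whose system of single edges is sparse. Let $D$ be the set of the other edges. For $d\in D$, choose a minimal set $X_d$ that contains the ends of $d$ and has $f(X_d)=3$. Then $|X_d|\ge3$.

By sparsity, each vertex has at least two neighbours in $X_d$ in the subgraph. By minimality, each vertex other than the ends of $d$ has at least three. Hence $G[X_d]$ has minimum degree at least 3. Since $G$ has maximum degree 4, two such sets that intersect share at least two vertices.

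Call the vertex sets of the components of the hypergraph $\{X_d\mid d\in D\}$ *clusters*. By submodularity, every cluster $C$ has $f(C)=3$. As $C$ spans at most $2|C|$ edges of $G$, it contains at most three edges of $D$.

**Rounds.** We treat the edges of $D$ one by one, starting with $R=\emptyset$. Between rounds, the following invariants hold.

- **(I1)** The path system covers all edges except those of $R$ and the untreated edges of $D$. It is sparse, and $f(C)=3$ for every cluster $C$.
- **(I2)** There is a family of vertex-disjoint good subdivisions in $G$, called *gadgets*. Every long path is a subpath of one of the six paths of a gadget.
- **(I3)** The ends of each $r\in R$ lie in a set $W_r$ with $f(W_r)=3$.

Each gadget and each set $W_r$ lies in a cluster. Let $Z_C$ be the union of those lying in $C$.

Consider the round for an edge $d$ in a cluster $C$. Let $Z$ be the set $Z_C$ at the start of the round, and let $s=|Z|+h$. Insert $d$ as a path. Call a set $X$ *critical* if $|X|\ge2$ and $f(X)=2$. Then the following holds.

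> **(∗)** All $X$ with $|X|\ge2$ have $f(X)\ge2$. Critical sets exist, and there are two vertices that lie in all of them.

Under (∗), submodularity shows that the intersection $W$ of all critical sets is critical. We call it the *core*. Since $C$ is critical, $W\subseteq C$.

**Shrinking the core.** While $|W|>c's$, for a large constant $c'$, we perform the following step. We will show that at most two gadgets of the present round exist when a step begins.

Obtain $U$ from $W$ by removing $Z$, the vertices of these gadgets, and the ends of the untreated edges. This removes $O(s)$ vertices, among them all vertices of $W$ on long paths. Every edge of $G[U]$ is a path of the system. Since $f(W)=2$, the graph $G[U]$ has at least $2|U|-O(s)\ge(2-\gamma)|U|$ edges. By Lemma 2, it contains a good subdivision $H$ with at most $h$ vertices.

Let $Y_0$ be the set of vertices of degree 2 in $H$. For $Y\subseteq Y_0$, let $f_Y$ be the function obtained by merging, at each $y\in Y$, the two paths along $H$. Call a set $X$ *bad for $Y$* if

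- $|X|\ge2$ and $f_Y(X)\le2$, and
- some vertex of $V(H)\setminus Y$ is not in $X$.

No set is bad for $\emptyset$, because $V(H)\subseteq W$. Let $Y$ be an inclusion-minimal set that has a bad set. If there is none, let $Y=Y_0$. In both cases, no proper subset of $Y$ has a bad set. Perform the merges for $Y$ and declare $H$ a gadget.

We verify (∗). By (a), $W$ is still critical. Suppose that $|X|\ge2$ and $f_Y(X)\le1$. By (a), some $y\in Y$ is not in $X$. Then $X$ is bad for $Y\setminus\{y\}$, a contradiction. It remains to find two vertices common to all critical sets.

*Case 1: no set is bad for $Y$.* Then $Y=Y_0$, and every critical set contains the four branch vertices of $H$. These four vertices have $f_Y\le8-6=2$, so they form the new core. The shrinking ends.

*Case 2: some set is bad for $Y$.* Then $Y\ne\emptyset$. Let $\ell$ be a long path created in this step. Critical sets that are not bad contain $V(H)\setminus Y$, and thus both ends of $\ell$.

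Now let $X$ be bad, and let $y$ be an inner vertex of $\ell$. Minimality gives $f_{Y\setminus\{y\}}(X)\ge3$. By (a), $y\notin X$, and $X$ meets $\ell$ on both sides of $y$. This holds for every inner vertex of $\ell$, so $X$ contains both ends of $\ell$ as well. Thus (∗) holds. The new core lies in $W$ and in a bad set. It is therefore smaller than $W$, and it misses a vertex of $H$ that is not an inner vertex of a long path.

At the end of the step, discard every gadget of the present round that is disjoint from the core, and undo its merges. This lowers no value of $f$ and does not change the value of the core. So (∗) and the core are preserved.

After a step in Case 2, every remaining gadget of the present round meets the core. It also has a vertex $z$ outside the core that is not an inner vertex of a long path. Take a cycle in the gadget through $z$ and a vertex of the core. This cycle is a union of paths of the system. Follow it from $z$ in each direction up to the first path that meets the core. This gives two loose ends of the core within the gadget.

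By (b), the core has at most four loose ends. So at most two gadgets of the present round remain, as promised, and at most three exist when the shrinking ends.

**Finishing the round.** Now $|W|\le c's$. We claim that some path consisting of a single edge $r$ has both ends in $W$. Otherwise, join the vertices of $W$ that are consecutive along a long path. This gives a simple graph on $W$ with $2|W|-2$ edges, which is a minor of the union of the long paths. That union has no $K_4$-minor, since the gadgets are disjoint and each has a path that is a single edge. But a graph on $W$ without a $K_4$-minor has at most $2|W|-3$ edges. This proves the claim.

Remove $r$, add it to $R$, and put $W_r=W$. Every critical set contains both ends of $r$, so the system is sparse again, and $f(W_r)=3$. Merges inside $C$ do not change $f(C)$, so (I1) holds. Invariant (I2) holds by construction.

For (I3), consider an earlier $r'\in R$ and let $X=W_{r'}$. If $X$ does not contain both ends of $r$, then $f(X)$ has not increased, so it is still 3. Otherwise $X\subseteq Z$ and $|X\cap W|\ge2$. At the start of the round we had $f(X\cap W)\ge3=f(X)$. The merges of this round avoid $Z$, and inserting $d$ lowers $f(X)$ whenever it lowers $f(X\cap W)$. So $f(X\cap W)\ge f(X)$ just before $r$ is removed. At that moment, submodularity gives $f(X\cup W)\le f(W)=2$. After the removal, $f(X\cup W)=3$, and we replace $W_{r'}$ by $X\cup W$.

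A round adds at most $3h+c's$ vertices to $Z_C$, and each cluster has at most three rounds. So in the end $|Z_C|=O(h)$. The blocks are the non-empty sets $Z_C$ and the remaining single vertices. ∎

### Proof of Lemma 4

Choose algebraically independent reals $\theta_\ell$ for $\ell\in\mathcal L$, and let $\mathbb K$ be the field they generate over $\mathbb Q$. Consider the equations
$$y_v-\theta_\ell x_v-\beta_\ell=0\qquad(v\in\ell\in\mathcal L)$$
in the unknowns $x_v,y_v,\beta_\ell$. Take a solution over $\mathbb K$ with as many distinct points as possible. Identify vertices placed at the same point. This leaves one equation for each incidence between a point $z$ and a path $\ell$.

**These equations are independent.** Otherwise, take a minimal dependent set with coefficients $\mu_{z\ell}\ne0$. Let it have $I$ incidences, $P$ points and $L$ paths. The coefficients satisfy
$$\sum_z\mu_{z\ell}=0,\qquad\sum_\ell\mu_{z\ell}=0,\qquad\sum_\ell\theta_\ell\mu_{z\ell}=0.$$
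So in this set each path has at least two points, and each point lies on at least three paths.

The translations and our solution span a three-dimensional space of solutions. Hence $I-1\le2P+L-3$. If every path had at least three points, then $I=\frac23I+\frac13I\ge2P+L$. So some path $\ell$ has exactly two points $z,z'$.

Apply the derivation $\partial/\partial\theta_\ell$ of $\mathbb K$ to the equations, and sum them with the coefficients $\mu$. All terms containing derivatives cancel, which leaves $\mu_{z\ell}(x_z-x_{z'})=0$. This is impossible for two distinct points on a non-vertical line.

**The solution is injective.** Suppose that a point $z$ represents a set $W$ with $|W|\ge2$. The equations with $v\in W$ have a solution space of dimension at least $f(W)\ge3$. So they have a solution $(q',\beta')$ that is not constant on $W$.

By independence, we can solve the identified system with right-hand side $-\beta'_\ell$ for the incidences $(z,\ell)$ and $0$ for all others. In that solution, add $q'_v$ to the position of each $v\in W$. The result solves the original equations and is not constant on $W$. Adding a small rational multiple of it to our solution gives more distinct points, a contradiction.

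So no vertices were identified, and the original equations are independent. The row of $M(p)$ for an edge $uv$ of $\ell$ is a non-zero multiple of the difference of the equations for $(u,\ell)$ and $(v,\ell)$. Paths contain no cycles, so these rows are independent. ∎

### Proof of Lemma 5

We parametrise placements as follows. A vertex that is not an inner vertex of a long path has two free coordinates. An inner vertex $v$ of a long path with ends $a,a'$ is placed at $p_a+t_v(p_{a'}-p_a)$, with a parameter $t_v$. Consider these polynomials in the parameters:

- a maximal minor of $M(p)$ that is non-zero at the placement of Lemma 4;
- $x_u-x_v$, for every edge $uv$ of $G$;
- $\det(p_v-p_u,\,p_w-p_u)$, for every edge $e=uv$ and vertex $w$ as in (B3).

None of them is the zero polynomial. For the second kind, rotate the placement of Lemma 4. For the third kind, note that $u,v,w$ do not lie on a common long path, since long paths are induced. So it suffices to find an injective placement in which three vertices are collinear only if they lie on a common long path.

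To obtain one, put the vertices with free coordinates in general position and add the others one at a time. The line of a long path contains no earlier vertex from outside that path. So only finitely many points of this line have to be avoided.

Each parameter moves only vertices of one block. It therefore occurs in at most $4b$ rows of $M(p)$ and in $O(b^2)$ of the other polynomials, each time with degree at most 2. Hence the product of all the polynomials has degree less than some $m=O(b^2)$ in each parameter.

By Fact B, the product is non-zero at a point whose free coordinates lie in $\{1,\dots,m\}$, and where the $i$-th inner vertex $v$ of each long path has
$$t_v\in\left\{\frac{(i-1)m+j}{bm+1}\;\middle|\;1\le j\le m\right\}.$$
This gives (B1)–(B3). After scaling by $bm+1$, all coordinates are integers of size $O(b^5)$, which gives (B4). ∎

### Proof of Lemma 6

Let $j=\lceil\log N\rceil+2$. We construct two colourings, one for supports with at least $3j$ elements and one for smaller supports. Their product works for all vectors, because a class with non-zero sum has a subclass with non-zero sum.

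**Large supports.** Give each vertex a uniformly random colour $(i,\sigma)\in\{1,\dots,2j\}\times\{0,1\}$. Fix a vector whose support has at least $3j$ elements. The probability that fewer than $j$ values of $i$ occur on the support is at most $2^{2j}2^{-3j}=2^{-j}$.

Now condition on the first components. For each value $i$ that occurs, the sum over the class $(i,1)$ vanishes with probability at most $1/2$, and these events are independent. So the vector fails with probability at most $2\cdot2^{-j}\le1/(2N)$. Hence some colouring works for all large supports.

**Small supports.** Colour the vertices uniformly at random with $K=12j(48\Delta)^2$ colours. For a connected set $X$ of size $m$ with $2\le m<3j$, let $A_X$ be the event that no colour occurs exactly once in $X$. In this event, at least $m/2$ vertices of $X$ repeat the colour of an earlier one. Thus
$$\Pr(A_X)\le2^m(m/K)^{m/2}\le(48\Delta)^{-m}.$$

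A vertex $v$ lies in at most $(3\Delta)^m$ connected sets of size $m$. With $\pi_X=(24\Delta)^{-|X|}$, we get $\sum_{X\ni v}\pi_X\le\sum_{m\ge2}8^{-m}<1/2$. Therefore
$$\pi_X\prod_{X'\cap X\ne\emptyset}(1-\pi_{X'})\ \ge\ \pi_X\,2^{-|X|}\ \ge\ \Pr(A_X).$$
By the Local Lemma, some colouring avoids all events $A_X$. In it, every small support has a colour that occurs exactly once, and the sum over that class is non-zero. ∎

### Proof of Lemma 7

Isolated vertices can be placed last, so we assume that there are none. Let $p$ be the placement of Lemma 5, and let $\theta_e$ be the slope of the edge $e$ in $p$. Call an edge *fixed* if its ends lie in the same block, and *free* otherwise. The edges of $R$ and of the long paths are fixed.

Orient each edge $e=uv$. For a placement $q$ with coordinates $(x_v,y_v)$, put
$$\delta_e(q)=x_u-x_v,\qquad g_e(q)=y_u-y_v-\theta_e(x_u-x_v).$$
By (B1) and (B2), the forms $g_e$ with $e\notin R$ are independent, and $\delta_e(p)\ne0$ for all $e$.

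**The perturbed system.** Let $\chi$ be a colouring of the free edges, to be chosen below. Take one variable $\eta_i$ for each colour $i$, and consider
$$g_e(q)=0\quad(e\notin R\text{ fixed}),\qquad g_e(q)=\eta_{\chi(e)}\,\delta_e(q)\quad(e\text{ free}).\tag{1}$$
Fix a maximal minor of this system that is non-zero at $\eta=0$, and let $\xi$ denote the coordinates outside its columns. Near $\eta=0$, the solutions of (1) are given by a rational map $q(\eta,\xi)$, and $q(0,\xi_0)=p$ for some $\xi_0$.

Every solution $q$ also satisfies $g_r(q)=0$ for all $r\in R$. To see this, note that all paths with at least two vertices in $W_r$ consist of fixed edges. Sum their equations between consecutive vertices of $W_r$. This gives $2|W_r|-3$ independent equations in the coordinates of $W_r$. Their solution space has dimension 3, so it is spanned by the translations and the restriction of $p$. The form $g_r$ vanishes on all of these.

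Thus, in a solution close to $p$, each fixed edge $e$ has slope $\theta_e$, and each free edge $e$ has slope $\theta_e+\eta_{\chi(e)}$.

**Incidences.** Let $e=uv$ be an edge, and let $w$ be a vertex that is not on the path of $e$. Put
$$\varphi(q)=y_w-y_u-\theta_e(x_w-x_u).$$
Define $\Phi_{e,w}=\varphi$ if $e$ is fixed, and $\Phi_{e,w}=\varphi-\eta_{\chi(e)}(x_w-x_u)$ if $e$ is free, both evaluated at $q(\eta,\xi)$. Then $w$ lies on the line through $e$ exactly if $\Phi_{e,w}=0$. We will choose $\chi$ so that none of these rational functions vanishes identically.

If $\varphi$ is not in the span of the forms $g_{e'}$ with $e'\notin R$, then $\Phi_{e,w}(0,\xi)\ne0$ for some $\xi$, whatever $\chi$ is. So suppose that $\varphi=\sum_{e'\notin R}\omega_{e'}g_{e'}$. Then $\varphi(p)=0$. By (B3), the block of $w$ contains neither $u$ nor $v$.

For each free edge $e'$, put $a_{e'}=\omega_{e'}\delta_{e'}(p)$. If $e$ is free, subtract from $a_e$ the value of $x_w-x_u$ at $p$. The vector $a$ does not depend on $\chi$. Substituting (1) into $\varphi$ gives
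$$\frac{\partial\Phi_{e,w}}{\partial\eta_i}(0,\xi_0)=\sum_{\chi(e')=i}a_{e'}.\tag{2}$$

**The support of $a$.** Let $\Omega$ be the graph formed by the edges $e'$ with $\omega_{e'}\ne0$. The vertices $u$ and $w$ lie in the same component of $\Omega$. Otherwise, moving the component of $w$ vertically would change $\varphi$ but none of the forms in the sum. There is no other component, since its edges would give a dependency among the forms $g_{e'}$.

Follow a path in $\Omega$ from $w$ until it first reaches $u$ or $v$. It leaves the block of $w$ through a free edge $e'\ne e$, and $a_{e'}\ne0$. So $a\ne0$.

Let $J$ be the graph on the free edges in which two edges are adjacent if they have ends in the same block, or in two blocks joined by an edge. Its maximum degree is $O(b^2)$. The graph $\Omega+e$ is connected, and fixed edges stay inside blocks. So any two free edges of $\Omega+e$ are linked by a sequence of such edges in which consecutive ones have ends in a common block. The support of $a$ consists of these free edges, except possibly $e$. It is therefore connected in $J$.

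**Conclusion.** There are at most $2n^2$ pairs $(e,w)$. Lemma 6 gives a colouring $\chi$ with $O(b^4\log^2n)$ colours such that, for each of the vectors $a$, the sum (2) is non-zero for some $i$. Hence no $\Phi_{e,w}$ vanishes identically.

Choose $(\eta,\xi)$ outside the zero sets of all these functions, and so close to $(0,\xi_0)$ that the strict monotonicity in (B2) persists. Then no edge $e$ contains a vertex other than its ends. Vertices off the path of $e$ are off its line, and vertices on that path appear in their order along it. Every vertex is an end of some edge, so the placement is also injective.

We have obtained a straight-line drawing of $G$. By (B4), it has $b^{O(1)}\cdot O(b^4\log^2n)$ slopes. ∎

### Proof of Theorem 3

Let $G'$ be the graph given by Lemma 1. It satisfies the hypotheses of Lemma 3 and has at most $n$ vertices, so $b=O(\log^2n)$. By Lemma 7, $\mathsf{sn}(G')=\log^{O(1)}n$. Hence $\mathsf{sn}(G)=O(\mathsf{sn}(G')^7)=\log^{O(1)}n$. ∎
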